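\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb R}
\def\bC{\mathbb C}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cS{\mathcal S}
\def\fa{\mathfrak a}
\def\fg{\mathfrak g}
\def\al{\alpha}
\def\la{\lambda}
\def\ph{\varphi}
\def\eps{\varepsilon}
\def\de{\partial}
\def\lan{\langle}
\def\ran{\rangle}
\def\thr{\varsigma}
\def\bx{\mathbf x}
\def\one{\mathbf 1}
\def\jet{\operatorname{jet}}

\title[The multiplier threshold on stratified groups]{The size of the multiplier threshold\\ on stratified groups of arbitrary step}
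\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $L$ is a sub-Laplacian on a stratified group, Schwartz functions of $L$ have Schwartz convolution kernels. The basic quantitative invariant of this correspondence is the Mihlin--H\"ormander threshold $\thr(L)$. It lies between $d/2$ and $Q/2$, where $d$ is the topological and $Q$ the homogeneous dimension, and it equals $d/2$ in many important cases.

We prove that no bound linear in $d$ holds: the largest threshold in dimension $d$ is of order $d^2$. We also prove that the bound $Q/2$ of Christ, Mauceri and Meda is asymptotically optimal in every step: the supremum of $\thr(L)/d$ over groups of step $s$ is exactly $s/2$.

In the opposite direction, $\thr(L)=d/2$ whenever the Lie algebra has an abelian ideal of codimension one, in particular on the model filiform groups of all steps. As a consequence, the pairs $(2\thr(L)/d,\,Q/d)$ are dense in the whole region allowed by the two known inequalities.
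\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a stratified Lie group of step $s$, with Lie algebra $\fg=\fg_1\oplus\cdots\oplus\fg_s$, and let $L=-\sum X_j^2$ be the sub-Laplacian defined by a basis of $\fg_1$. The topological and the homogeneous dimension of $G$ are
$$
d=\sum_j\dim\fg_j\ ,\qquad Q=\sum_j j\dim\fg_j\ .
$$
They satisfy $d\le Q\le sd$, and $Q\le d^2/2$ if $d\ge2$.

By a theorem of Hulanicki \cite{Hu}, the convolution kernel $K_F$ of $F(L)$ is a Schwartz function whenever $F$ is. The version of this theorem for commuting operators gives one half of the Schwartz correspondence for Gelfand pairs of polynomial growth \cite{ADR1}. Control of the orders of the Schwartz norms in that half is one of the tools used by Astengo, Di Blasio and Ricci \cite{ADR2} for the complex motion group. Already for the single operator $L$, this raises a basic question: how many derivatives of $F$ are needed to make $K_F$ integrable?

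The question is usually put in scale-invariant form. Fix a nonzero $\chi_0\in C_c^\infty(0,\infty)$ and consider, for $\nu>1/2$, the property
\begin{enumerate}
\item[(M$_\nu$)] $\|F(L)\|_{L^1\to L^{1,\infty}}\le C\sup_{r>0}\|\chi_0\,F(r\,\cdot)\|_{H^\nu}$ for all bounded Borel functions $F$,
\end{enumerate}
where $H^\nu$ is the $L^2$ Sobolev space on $\bR$. The {\it multiplier threshold} $\thr(L)$ is the infimum of the $\nu$ for which (M$_\nu$) holds. One always has
\begin{equation}\label{known}
d/2\le\thr(L)\le Q/2\ .
\end{equation}
The upper bound is due to Christ \cite{Ch} and to Mauceri and Meda \cite{MaMe}, the lower bound to Martini, M\"uller and Nicolussi Golo \cite{MMN}.

M\"uller and Stein \cite{MS} and Hebisch \cite{He} discovered that the threshold is $d/2$ on Heisenberg and related groups. The same value was later found on further classes of groups of step two \cite{Ma3,MM1}, and recently by Han and Yang \cite{HY} on the Engel group, which has step three. In step two one also knows that $\thr(L)<Q/2$ \cite{MM2}. These results suggest that the threshold is governed by $d$ rather than by $Q$. Whether it always equals $d/2$ is recorded as an open problem in \cite{Ma3,HY}; see also \cite{MM3}.

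We show that in general $d$ does not even give the order of magnitude of the threshold.

\begin{theorem}\label{quadratic}
For every sufficiently large $d$ there are a stratified group of dimension $d$ and a sub-Laplacian $L$ on it with
$$
\thr(L)\ge d^2/150\ .
$$
\end{theorem}

Since $\thr(L)\le d^2/4$ by \eqref{known}, the exponent 2 is optimal. When the step is prescribed, we obtain the best constant.

\begin{theorem}\label{step}
For every $s\ge2$ and $\eps\in(0,1)$ there are a stratified group of step $s$ and a sub-Laplacian $L$ on it with
$$
\thr(L)\ge(1-\eps)\,sd/2\ge(1-\eps)\,Q/2\ .
$$
Hence the supremum of $\thr(L)/d$ over groups of step $s$ equals $s/2$.
\end{theorem}

A large step is not enough, by itself, to raise the threshold.

\begin{theorem}\label{filiform}
If $\fg$ has an abelian ideal of codimension one, then $\thr(L)=d/2$ for every sub-Laplacian $L$ on $G$.
\end{theorem}

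This applies to the model filiform group of any dimension $d$, which has step $d-1$ and $Q=1+d(d-1)/2$. The case $d=4$ gives the threshold found in \cite{HY}. Together, the last two theorems show that \eqref{known} is the only asymptotic constraint on the ratios of $d$, $Q$ and $\thr(L)$.

\begin{corollary}\label{dense}
As $G$ and $L$ vary, the points $\big(2\thr(L)/d,\,Q/d\big)$ form a dense subset of $\{(X,Y):1\le X\le Y\}$.
\end{corollary}

The groups that we study are semidirect products with an abelian normal subgroup. As for the motion group in \cite{ADR2}, the Euclidean Fourier transform along that subgroup turns convolution operators into operator-valued multipliers. Here $L$ becomes a family of Schr\"odinger operators $L_H+|P|^2$ on a smaller group $H$, where $P$ ranges over a vector space of polynomial maps.

For the lower bounds, $H$ is a group of $k$-jets, with base variable $x$ and with $z_0$ denoting the value of a jet. Two of the components of $P$ are $z_0-f(x)$ and $g(x)z_0+A(x)$. The first keeps a particle of bounded energy close to the graph of the $k$-jet of $f$. On that graph the second equals $A+gf$, which is a {\it nonlinear} function of $P$. Over a distance $t$, the function $f$ can reach the size $t^{k+1}$ while its derivatives of order $k+1$, the only ones that affect the kinetic energy, stay bounded. In time $t$ the particle thus acquires a phase of size $t^{k+2}$ which is bilinear in $(f,g)$. As in the Beurling--Helson theorem \cite{BH}, a nonlinear phase has a large norm in the Fourier algebra. Most coefficients of $f$ and $g$ contribute a factor $t^{(k+2)/2}$ to this norm, whereas a Euclidean variable contributes $t^{1/2}$.

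After the preliminaries in Sections 2 and 3, we prove
\begin{enumerate}[(i)]
\item that a particle in its transversal ground state can be steered along a sufficiently curved path (Section 4);
\item that this forces fast growth of the $L^1$ norm of the heat kernel at complex time (Section 5);
\item that for $H=\bR$ the particle is confined to an interval, which gives an $L^1$ estimate of Euclidean type (Section 6).
\end{enumerate}
The results stated above are deduced in Section 7. In Theorems \ref{quadratic} and \ref{step} we use one particular sub-Laplacian on each group, and we do not compute its threshold exactly.

\section{Notation and definitions}

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the asymptotic parameters. Constants may depend on the group. A quantity depending on $R\ge2$ is {\it negligible} if it is $O(R^{-N})$ for every $N$.

\subsection{Functional calculus}\label{calculus}
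Let $|\gamma|$ be the control distance of $\gamma\in G$ from the identity. Balls of radius $r$ have measure $cr^Q$. The kernel $K_F$ is defined by $F(L)\phi=\phi*K_F$. A {\it word of length $j$} is a product of $j$ elements of $\fg_1$ in the enveloping algebra. We use the following known facts.

\begin{enumerate}[(a)]
\item If $F\in\cS(\bR)$, then $K_F\in\cS(G)$ \cite{Hu}. For every unitary representation $\pi$, the operator $d\pi(L)$ is essentially self-adjoint on smooth vectors and, see \cite{Ma1},
$$
F\big(d\pi(L)\big)=\int_GK_F(\gamma^{-1})\,\pi(\gamma)\,d\gamma\ .
$$
\item $\|K_F\|_2^2=c\int_0^\infty|F(\la)|^2\la^{Q/2-1}\,d\la$ \cite{Ch}.
\item The kernel of $\cos(t\sqrt L)$ is supported where $|\gamma|\le|t|$; see \cite{Si}.
\item If $A$ is a word of length at most $2j$, then
$$
\|d\pi(A)\phi\|\le C_A\big\|\big(1+d\pi(L)\big)^j\phi\big\|\ ,
$$
with $C_A$ independent of the unitary representation $\pi$. For the regular representation this is in \cite{Fo}. It passes to every $\pi$ because $G$ is amenable and $A(1+L)^{-j}e^{-\eps L}$ has an integrable kernel for $\eps>0$.
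\item If $\nu>1/2$ and $\|K_F\|_1\le C\|F\|_{H^\nu}$ for all $F$ supported in $[1/2,2]$, then $\thr(L)\le\nu$; see \cite[Thm.~4.6]{Ma2} and \cite[Sect.~1]{MM2}.
\end{enumerate}

The next two lemmas are standard consequences of these facts.

\begin{lemma}\label{tail}
Let $F=F_R$ satisfy $\sup_{\la\ge0}(1+\la)^n|F^{(j)}(\la)|\le C_{j,n}R^{j+1}$ for all $j,n$. Then $\int_{|\gamma|>R^{1+\eps}}|K_F|$ is negligible for every $\eps>0$.
\end{lemma}

\begin{proof}
Put $\tilde F(\la)=F(\la^2)$. Let $\phi$ be an even Schwartz function whose Fourier transform is supported in $[-1,1]$ and equals 1 near 0, and let $\phi_r=r\phi(r\,\cdot)$ for $r\ge1$. By (c), $K_F$ coincides on $\{|\gamma|>r\}$ with the kernel of $(\tilde F-\tilde F*\phi_r)(\sqrt L)$. By Taylor's formula and (b), this kernel has $L^2$ norm $O(R^{j+1}r^{-j})$ for every $j$. Apply the Cauchy--Schwarz inequality on dyadic annuli.
\end{proof}

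\subsection{The heat kernel at complex time}
As in \cite{MM2}, we test (M$_\nu$) on multipliers of Schr\"odinger type. Let $\kappa_t$ be the kernel of $e^{-(1+it)L}$, and set
$$
\sigma(L)=\limsup_{t\to+\infty}\frac{\log\|\kappa_t\|_1}{\log t}\ .
$$
We have $\|\kappa_{-t}\|_1=\|\kappa_t\|_1\ge1$. This norm is multiplicative under direct products, a product being equipped with the sum of the sub-Laplacians.

\begin{lemma}\label{sigma}
$\sigma(L)\le\thr(L)\le\sigma(L)+\frac12$.
\end{lemma}

\begin{proof}
The function $\kappa_t$ is obtained by applying $e^{-(1/2+it)L}$ to a fixed Schwartz function. By Lemma \ref{tail} and H\"older's inequality, for $1<p\le2$ and $t\ge2$,
\begin{equation}\label{Lp}
\|\kappa_t\|_1\lesssim 1+t^{(1+\eps)Q/p'}\,\|e^{-(1/2+it)L}\|_{L^p\to L^p}\ .
\end{equation}
If (M$_\nu$) holds, the last norm is $O(t^\nu)$ by interpolation. Letting $p\to1$ we get $\sigma(L)\le\nu$.

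Conversely, let $F$ be supported in $[1/2,2]$ and put $F_1(\la)=e^\la F(\la)$. By Fourier inversion,
$$
\|K_F\|_1\lesssim\int_\bR|\widehat{F_1}(t)|\,\|\kappa_t\|_1\,dt\lesssim\|F\|_{H^\nu}
$$
for every $\nu>\sigma(L)+\frac12$. Now apply (e).
\end{proof}

\section{The groups $V^*\rtimes H$ and their Schr\"odinger operators}

\subsection{Semidirect products}\label{semidirect}
We use the familiar realization of Schr\"odinger operators with polynomial potentials as images of a sub-Laplacian, cf. \cite{DHJ}.

Let $H$ be a stratified group with sub-Laplacian $L_H$. Let $V$ be a finite-dimensional space of polynomial maps $P:H\to\bR^n$ which contains the constants and is invariant under left translations and dilations. Then $H$ acts on $V^*$ by $(\bx\cdot u)(P)=u\big(P(\bx\,\cdot)\big)$. We define $G=V^*\rtimes H$ by
$$
(u,\bx)(u',\bx')=(u+\bx\cdot u',\,\bx\bx')\ .
$$

Give weight $j+1$ to the dual of the subspace of $V$ of homogeneous degree $j$. This grades $\fg$. The first layer is spanned by the first layer of $H$ and by the functionals $U_b(P)=P_b(e)$, $1\le b\le n$. The iterated brackets of the $U_b$ with the first layer of $H$ evaluate all derivatives of $P$ at the identity, so they span $V^*$. Hence $G$ is stratified. We equip it with the sub-Laplacian $L$ defined by the $U_b$ together with the basis that defines $L_H$.

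For $P\in V$, the formula
\begin{equation}\label{piP}
\pi_P(u,\bx')\phi(\bx)=e^{i(\bx\cdot u)(P)}\phi(\bx\bx')
\end{equation}
defines a unitary representation of $G$ on $L^2(H)$, and
$$
d\pi_P(L)=L_P:=L_H+|P|^2\ .
$$
The partial Fourier transform $\widehat K(P,\bx)=\int_{V^*} K(u,\bx)e^{-iu(P)}\,du$ decomposes the right regular representation of $G$ into the $\pi_P$. In particular it intertwines $F(L)$ with $F(L_P)$.

\subsection{Jet groups}
Fix integers $k\ge0$ and $m,q\ge1$. Let $W$ be the space of polynomial maps $z:\bR^m\to\bR^q$ of degree at most $k$, with coordinates $z_\al=\de^\al z(0)\in\bR^q$, $|\al|\le k$. We set
$$
J=\dim W=q\binom{m+k}{k}\ .
$$
The {\it jet group}, cf. \cite{Wa}, is $H=\bR^m\times W$ with the product
$$
(x,z)(x',z')=\big(x+x',\,z(\cdot+x')+z'\big)\ .
$$
It is stratified of step $k+1$, and $z_\al$ has weight $k+1-|\al|$. A basis of the first layer consists of the components of the $\de_{z_\al}$ with $|\al|=k$ and of the fields
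$$
X_j=\de_{x_j}+Z_j\ ,\qquad Z_j=\sum_{|\al|<k}z_{\al+e_j}\cdot\de_{z_\al}\ ,\qquad 1\le j\le m\ .
$$
Thus $L_H=-\sum X_j^2-\Delta_k$, where $\Delta_k$ is the Laplacian in the variables $z_\al$ with $|\al|=k$.

For $f:\bR^m\to\bR^q$, let $\jet f(x)\in W$ be the point with coordinates $\de^\al f(x)$. The change of variables $w=z-\jet f(x)$ preserves Lebesgue measure and $\Delta_k$. It transforms $X_j$ into
\begin{equation}\label{shear}
\de_{x_j}+Z_j-\sum_{|\al|=k}\de^{\al+e_j}f(x)\cdot\de_{w_\al}\ ,
\end{equation}
where $Z_j$ is now written in the variable $w$.

\subsection{Two families of groups}\label{families}
Let $H$ be a jet group, and fix integers $M\ge1$, $n_1\ge k+1$ and $n_2\ge0$. Let $V$ consist of the maps
\begin{equation}\label{V}
P(x,z)=\big(bz_0+f(x),\ g(x)z_0+A(x),\ \ell(x)\big)\in\bR^q\times\bR^M\times\bR^m\ ,
\end{equation}
where $b\in\bR$, $\ell$ is affine, and $f$, $g$, $A$ are polynomials of degree at most $n_1$, $n_2$, $n_1+n_2$ respectively. The values of $g$ are $M\times q$ matrices.

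A left translation of $H$ translates $x$ and adds to $z_0$ a polynomial in $x$ of degree at most $k$. So $V$ satisfies the assumptions of subsection \ref{semidirect}, and $G=V^*\rtimes H$ has step $n_1+n_2+1$.

We denote by $\cG$ the space of the $g$'s and by $\cA$ the space of the $A$'s. We also select a subspace $\cF$ of the space of the $f$'s, and an element $v_0\in\cA$ with $v_0(0)=0$. Two choices will be used.
\begin{enumerate}
\item[(I)] Here $n_1=k+1$, $n_2=0$ and $M=\binom{m+k}{k+1}$. The space $\cF$ consists of the $f$ which are homogeneous of degree $k+1$, and $v_0(y)=(y^\al)_{|\al|=k+1}$.
\item[(II)] Here $m=q=M=1$ and $n_1=n_2=4k+3$. The space $\cF$ consists of all $f$ of degree at most $n_1$, and $v_0(y)=y^2$.
\end{enumerate}
In both cases $gf\in\cA$ for $g\in\cG$ and $f\in\cF$, and the spaces $\cF$, $\cG$ have the same dimension $D$. In case (I), $D=qM$. In case (II), $D=4J$. We fix Euclidean norms on $\cF$, $\cG$ and $\cA$.

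\begin{lemma}\label{gram}
Let $y:[0,\tau]\to\bR^m$ be a continuous curve on which no nonzero polynomial of degree at most $n_1+1$ vanishes identically. Then the bilinear form
$$
(g,f)\longmapsto\int_0^\tau v_0\big(y(t)\big)\cdot(gf)\big(y(t)\big)\,dt
$$
is nondegenerate on $\cG\times\cF$.
\end{lemma}

\begin{proof}
In case (I), write $f=Bv_0$ with $B$ a $q\times M$ matrix. The form equals $\operatorname{tr}(gB\Gamma)$, where $\Gamma=\int_0^\tau v_0(y)\,{}^tv_0(y)\,dt$ is positive definite by assumption. In case (II), its value at $g=f\ne0$ is $\int_0^\tau\big(yf(y)\big)^2dt>0$.
\end{proof}

In Sections 4 and 5, $G$ is a fixed group of type (I) or (II).

\section{The transversal ground state}

Let $v=cv_0$ with $c>0$, and let $\ell:\bR^m\to\bR^m$ be linear. For $y,\xi\in\bR^m$ and $\theta=(f,g)\in\cF\times\cG$, consider the symmetric operator on $L^2(W)$
\begin{equation}\label{T}
\begin{aligned}
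T(y,\xi,\theta)={}&-\sum_j\Big(i\xi_j+Z_j-\sum_{|\al|=k}\de^{\al+e_j}f(y)\cdot\de_{w_\al}\Big)^2-\Delta_k\\
&+|w_0|^2+|g(y)w_0+v(y)|^2+|\ell(y)|^2\ .
\end{aligned}
\end{equation}
Let $\cB$ be the Banach space of $C^2$ functions on $W$ whose derivatives of order at most 2 are $O\big((1+|w|)^{-J-3}\big)$.

\begin{lemma}\label{ground}
Near $(y,\xi,\theta)=0$ there are real-analytic functions $E$ and $\Omega$, with values in $[0,\infty)$ and in $\cB$ respectively, such that
$$
T\Omega=E\Omega\ ,\qquad\|\Omega\|_{L^2(W)}=1\ .
$$
Moreover,
\begin{equation}\label{E0}
E(y,\xi,0)=E_0(\xi)+|v(y)|^2+|\ell(y)|^2\ ,
\end{equation}
where $E_0$ is even, does not depend on $c$ and $\ell$, and has positive definite Hessian at $0$.
\end{lemma}

\begin{proof}
We first study $T_0=T(0,0,0)=-\sum Z_j^2-\Delta_k+|w_0|^2$. The map $P=(z_0,0,0)$ is invariant under left translations by $\bR^m\times\{0\}$. Therefore \eqref{piP}, applied to functions independent of $x$, defines a unitary representation of $G$ on $L^2(W)$. It maps $L$ to $T_0$.

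Since $[Z_j,w_\al]=w_{\al+e_j}$ and $[\de_{w_{\al+e_j}},Z_j]=\de_{w_\al}$ for $|\al|<k$, every differential operator on $W$ with polynomial coefficients is a linear combination of images of words. Let $\cD_n$ be the domain of $T_0^n$. By (d), the norm of $\cD_n$ dominates any given Schwartz seminorm when $n$ is large. Hence $T_0$ has compact resolvent and Schwartz eigenfunctions. We fix $n$ such that $\cD_n$ embeds continuously in $\cB$.

If $\Omega_0$ is a real eigenfunction for the lowest eigenvalue, then so is $|\Omega_0|$, by the variational principle. The vector fields in $T_0$ satisfy H\"ormander's condition on $W$, so $|\Omega_0|$ has no zeros, by Bony's maximum principle \cite{Bo}. It follows that the lowest eigenvalue is simple. We take $\Omega_0>0$ with $\|\Omega_0\|_2=1$.

The operator $T$ is a polynomial in $(y,\xi,\theta)$ whose coefficients are combinations of images of words of length at most 2. By (d), these map $\cD_{n+1}$ continuously to $\cD_n$. Apply the analytic implicit function theorem to the equations
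$$
(T-E)\Omega=0\ ,\qquad\lan\Omega,\Omega_0\ran=1\ ,\qquad(E,\Omega)\in\bC\times\cD_{n+1}\ .
$$
The linearization is invertible because the eigenvalue is simple and isolated. We obtain $E$ and, after normalization, $\Omega$. For real parameters $E\ge0$, since $T$ is symmetric and nonnegative. Local uniqueness gives \eqref{E0}. It also shows that $E_0$ is even, because complex conjugation changes $\xi$ into $-\xi$.

For the Hessian we use the ground state transform, as is done for effective masses in \cite{KS}. If $\phi$ is $C^2$ with compact support, integration by parts gives
$$
\big\lan\big(T(0,\xi,0)-E_0(0)\big)(\Omega_0\phi),\Omega_0\phi\big\ran=\int_W\Big(\sum_j|(Z_j+i\xi_j)\phi|^2+\sum_{|\al|=k}|\de_{w_\al}\phi|^2\Big)\Omega_0^2\,dw\ .
$$
Put $\phi_\xi=\Omega(0,\xi,0)/\Omega_0$. By truncation and Fatou's lemma, $E_0(\xi)-E_0(0)$ is at least the right-hand side with $\phi=\phi_\xi$. In particular the Hessian is nonnegative.

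Suppose that it vanishes in the direction $\xi$. We have $\phi_{\eps\xi}=1+\eps\phi'+O(\eps^2)$ locally in $C^1$, for some function $\phi'$. Dividing the inequality by $\eps^2$ and letting $\eps\to0$, we find that $Z_j\phi'+i\xi_j=0$ for all $j$ and $\de_{w_\al}\phi'=0$ for $|\al|=k$. Then the function $i\xi\cdot x+\phi'(z)$ on $H$ is annihilated by the whole first layer. It is therefore constant, and $\xi=0$.
\end{proof}

The component $\ell$ in \eqref{V} serves to bend the trajectories of the Hamiltonian system
\begin{equation}\label{hamilton}
\dot y=\de_\xi E(y,\xi,\theta)\ ,\qquad\dot\xi=-\de_yE(y,\xi,\theta)\ .
\end{equation}

\begin{lemma}\label{curve}
One can choose $c$, $\ell$ and a solution $\big(y_0(t),\xi_0(t)\big)$, $0\le t\le1$, of \eqref{hamilton} with $\theta=0$, such that $y_0$ satisfies the assumption of Lemma \ref{gram} on $[0,\tau]$ for every $\tau\in(0,1]$.
\end{lemma}

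\begin{proof}
Write $E_0(\xi)=E_0(0)+|B\xi|^2+O(|\xi|^4)$ with $B$ symmetric and positive definite. Take $\ell(y)=\operatorname{diag}(\omega_1,\dots,\omega_m)B^{-1}y$, with the $\omega_j$ linearly independent over $\mathbb Q$. The quadratic Hamiltonian $|B\xi|^2+|\ell(y)|^2$ has a trajectory with
$$
y_*(t)=B\,{}^t(\cos2\omega_1t,\dots,\cos2\omega_mt)\ ,\qquad\xi_*(0)=0\ .
$$
The closure of $y_*(\bR)$ has interior points. By analyticity, no nonzero polynomial vanishes on $y_*([0,1])$. So the Gram matrix in $L^2(0,1)$ of the monomials $y_*^\al$, $|\al|\le n_1+1$, is invertible.

Let $(y_0,\xi_0)$ solve \eqref{hamilton} with $\theta=0$ and initial point $(\eps y_*(0),0)$. By \eqref{E0}, $y_0/\eps$ tends to $y_*$ uniformly on $[0,1]$ as $(c,\eps)\to(0,0)$. Fix $c$ small, and then $\eps$ so small that the solution stays in the neighbourhood of Lemma \ref{ground}. The Gram matrix for $y_0/\eps$ is invertible, which proves the claim for $\tau=1$. It follows for every $\tau$ because $y_0$ is analytic.
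\end{proof}

These choices are now fixed. For small $\theta$, let $\big(y_\theta(t),\xi_\theta(t)\big)$, $0\le t\le1$, be the solution of \eqref{hamilton} with the same initial point. It depends smoothly on $\theta$. We denote by $\mathcal E_\theta$ the constant value of $E$ along it.

\section{Growth of the heat kernel at complex time}

The two subsections below prove the following estimate.

\begin{theorem}\label{lower}
Let $G$ be of type {\rm(I)} or {\rm(II)}, with $D>2J$. Then, for all large $t$,
$$
\|\kappa_t\|_1\gtrsim t^{(k+2)(D-2J)-m/2}\ .
$$
\end{theorem}

\subsection{Wave packets}
Let $0<h\le1$, $\theta=(f,g)\in\cF\times\cG$ and $a\in\cA$. We set
$$
f_h(x)=h^{-k-1}f(hx)\ ,\qquad w=z-\jet f_h(x)\ ,
$$
and
\begin{equation}\label{Ptheta}
P_{\theta,a}(x,z)=\big(w_0,\ g(hx)w_0+v(hx)+h\,a(hx),\ \ell(hx)\big)\ .
\end{equation}
Since $w_0=z_0-f_h(x)$, this is an element of $V$. We write $L_{\theta,a}$ for $L_{P_{\theta,a}}$. By \eqref{shear}, in the variables $(x,w)$ the operator $L_{\theta,0}$ is given by \eqref{T} with $y$ replaced by $hx$ and $i\xi$ replaced by $\de_x$.

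We use a crude form of the wave packets of the time-dependent Born--Oppenheimer approximation \cite{Ha}. Fix $\ph\in C_c^\infty(\bR^m)$ with $\|\ph\|_2=1$. For $0\le t\le1$, abbreviate $y=y_\theta(t)$ and $\xi=\xi_\theta(t)$, and put
$$
\eta=\frac{hx-y}{\sqrt h}\ ,\qquad D_\eta=-i\de_\eta\ ,\qquad S=\int_0^t(\xi_\theta\cdot\dot y_\theta-\mathcal E_\theta)\,dt'\ .
$$
Define $\psi_\theta(t)\in L^2(H)$ by
\begin{equation}\label{packet}
\begin{aligned}
\psi_\theta(t)(x,z)&=h^{m/4}\,e^{i(S+\xi\cdot(hx-y))/h}\,\Phi(t,\eta,w)\ ,\\
\Phi&=\ph\,\Omega+\sqrt h\,\big(\eta\ph\cdot\de_y\Omega+D_\eta\ph\cdot\de_\xi\Omega\big)\ ,
\end{aligned}
\end{equation}
where $\Omega$ and its derivatives are evaluated at $(y,\xi,\theta)$. Then $\|\psi_\theta(t)\|_2=\|\Phi\|_2=1+O(\sqrt h)$. These functions have compact support in $x$ and take values in $\cB$ as functions of $w$. Truncation and regularization show that they belong to the domain of $L_{\theta,a}$.

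For $0<\tau\le1$, define $\la_\tau\in\cA^*$ and a matrix coefficient $\mu_\tau$ by
\begin{align*}
\la_\tau(a)&=2\int_0^\tau v\big(y_0(t)\big)\cdot a\big(y_0(t)\big)\,dt\ ,\\
\mu_\tau(\theta,a)&=e^{\mathcal E_\theta+i\la_\tau(a)}\,\big\lan e^{-(1+i\tau/h)L_{\theta,a}}\psi_\theta(0),\,\psi_\theta(\tau)\big\ran\ .
\end{align*}

\begin{lemma}\label{propagation}
There are constants $C_0,C_1\ge1$ such that, for small $\theta$, for $h,\tau\in(0,1]$ and for all $a\in\cA$, we have $|\mu_\tau(\theta,a)|\le C_1$ and
$$
|\mu_\tau(\theta,a)-1|\le C_0\tau+C(a)\big(|\theta|+\sqrt h\big)\ ,
$$
where $C(a)$ is bounded on bounded subsets of $\cA$.
\end{lemma}

\begin{proof}
The first bound holds because $L_{\theta,a}\ge0$.

For the second, we compute how the operators act on $\Phi$. Multiplication by $hx$ becomes multiplication by $y+\sqrt h\,\eta$, and $-i\de_x$ becomes $\xi+\sqrt h\,D_\eta$. Hence $L_{\theta,0}$ becomes
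\begin{equation}\label{expansion}
T+\sqrt h\,\big(\eta\cdot\de_yT+D_\eta\cdot\de_\xi T\big)+hT_2\ .
\end{equation}
Here $T_2$ is a finite sum, with bounded coefficients, of polynomial differential operators in $\eta$ composed with images of words of length at most 2 acting in $w$. By \eqref{hamilton}, $ih\de_t$ becomes
$$
E+\sqrt h\,\big(\eta\cdot\de_yE+D_\eta\cdot\de_\xi E\big)+ih\de_t\ .
$$
Apply the difference of these two operators to $\Phi$. The term of order zero is $\ph\,(T-E)\Omega=0$. The coefficient of $\sqrt h$ is
$$
\eta\ph\cdot\de_y\big((T-E)\Omega\big)+D_\eta\ph\cdot\de_\xi\big((T-E)\Omega\big)=0\ .
$$
Therefore
$$
\|(L_{\theta,0}-ih\de_t)\psi_\theta(t)\|_2\le C_0h\ .
$$

Next,
$$
L_{\theta,a}-L_{\theta,0}=2h\,a(hx)\cdot\big(g(hx)w_0+v(hx)\big)+h^2|a(hx)|^2\ ,
$$
and $hx=y_0(t)+O(|\theta|+\sqrt h)$ on the support of $\psi_\theta(t)$. So this operator acts on $\psi_\theta(t)$ as the scalar $h\,\de_t\la_t(a)$, up to an error of norm at most $hC(a)(|\theta|+\sqrt h)$. Duhamel's formula, applied to $e^{-i\la_t(a)}\psi_\theta(t)$, gives
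$$
\big\|e^{-i\tau L_{\theta,a}/h}\psi_\theta(0)-e^{-i\la_\tau(a)}\psi_\theta(\tau)\big\|_2\le C_0\tau+C(a)\big(|\theta|+\sqrt h\big)\ .
$$
Finally, by the spectral theorem and \eqref{expansion},
$$
\big\|(e^{-L_{\theta,a}}-e^{-\mathcal E_\theta})\psi_\theta(0)\big\|_2\le\big\|(L_{\theta,a}-\mathcal E_\theta)\psi_\theta(0)\big\|_2\le C(a)\sqrt h\ .
$$
The last two inequalities imply the claim.
\end{proof}

The error $C_0\tau$ does not tend to zero with $h$. What matters below is that it does not depend on $a$.

\subsection{An average of matrix coefficients}
We need an elementary estimate for quadratic phases.

\begin{lemma}\label{fresnel}
Let $\Lambda>0$, and let $\Psi$ be a real quadratic polynomial on $\bR^n$ with Hessian $\Lambda B$, where $\|B\|,\|B^{-1}\|\le C$. Let $\phi\in C_c^\infty(\bR^n)$ satisfy $|\de^\al\phi|\le A\Lambda^{|\al|/2}$ for $|\al|\le n+1$. Then
$$
\Big|\int_{\bR^n}e^{i\Psi}\phi\,\Big|\le C'A\,\Lambda^{-n/2}\ ,
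$$
where $C'$ depends only on $n$ and $C$.
\end{lemma}

\begin{proof}
After a dilation and a translation, we may assume that $\Lambda=1$ and $\nabla\Psi(x)=Bx$. The operator $(1+|Bx|^2)^{-1}(1-iBx\cdot\nabla)$ fixes $e^{i\Psi}$. Its coefficients and all their derivatives are $O\big((1+|x|)^{-1}\big)$. Integrate by parts $n+1$ times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
We make the following choices, in this order and independently of $h$.
\begin{enumerate}[(1)]
\item Set $\tau=1/(4C_0)$ and $\la=\la_\tau$. By Lemmas \ref{gram} and \ref{curve}, the form $\la(gf)$ is nondegenerate on $\cG\times\cF$.
\item Choose $r>0$ such that the forms $\la'(gf)$ with $|\la'-\la|\le r$ have singular values bounded away from zero.
\item Choose a Schwartz function $\rho\ge0$ on $\cA$, with integral 1, whose Fourier transform is supported in the ball of radius $r$.
\item Choose a ball $\cA_0\subset\cA$ outside which $\rho$ has integral at most $1/(10C_1)$.
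\item Choose $\beta\in C_c^\infty(\cF\times\cG)$, nonnegative and with integral 1. By Lemma \ref{propagation} we can take its support so close to 0 that $\operatorname{Re}\mu_\tau\ge1/2$ on $\operatorname{supp}\beta\times\cA_0$ for all small $h$.
\end{enumerate}
For small $h$, these choices and property (a) in subsection \ref{calculus} give
\begin{equation}\label{duality}
\frac14\le\Big|\iint\mu_\tau(\theta,a)\,\beta(\theta)\rho(a)\,da\,d\theta\Big|\le\|\kappa_{\tau/h}\|_1\,\sup_{\gamma\in G}|\Theta(\gamma)|\ ,
\end{equation}
where
$$
\Theta(\gamma)=\iint e^{\mathcal E_\theta+i\la(a)}\big\lan\pi_{P_{\theta,a}}(\gamma)\psi_\theta(0),\psi_\theta(\tau)\big\ran\,\beta(\theta)\rho(a)\,da\,d\theta\ .
$$

Fix $\gamma=(u,\bx')$ with $\bx'=(x',z')$. By \eqref{piP}, $\Theta(\gamma)=\int_HI(\bx)\,d\bx$, where
\begin{align*}
I(\bx)&=\iint e^{i\la(a)+i(\bx\cdot u)(P_{\theta,a})}\,\phi(\theta)\rho(a)\,da\,d\theta\ ,\\
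\phi(\theta)&=e^{\mathcal E_\theta}\beta(\theta)\,\psi_\theta(0)(\bx\bx')\,\overline{\psi_\theta(\tau)(\bx)}\ .
\end{align*}
Fix also $\bx=(x,z)$. Define $\la'\in\cA^*$ by $\la'(A)=-h\,(\bx\cdot u)\big(0,A(h\,\cdot),0\big)$. The only term of \eqref{Ptheta} which is not affine in $(\theta,a)$ is $-h^{-k-1}(gf)(hx)$, in the second component. Hence
$$
(\bx\cdot u)(P_{\theta,a})=-\la'(a)+\Psi(\theta)\ ,\qquad\Psi(\theta)=h^{-k-2}\la'(gf)+\text{an affine function of }\theta\ .
$$
The integral in $a$ is bounded by 1, and it vanishes unless $|\la'-\la|\le r$. We may therefore assume this inequality, and then $|I(\bx)|\le\big|\int e^{i\Psi}\phi\,d\theta\big|$.

The conditions
$$
\jet f_h(x)=0\ ,\qquad\jet f_h(x+x')=0
$$
amount to $2J$ linear equations on $f\in\cF$. Let $\cF'$ be a space of solutions of dimension $D-2J$, chosen independently of $z$. Write $\la'(gf)=\lan g,Bf\ran$ with $B:\cF\to\cG$, and put $\cG'=B\cF'$. By (2), the restriction of this form to $\cG'\times\cF'$ has singular values bounded above and away from zero, uniformly in $\gamma$, $\bx$ and $h$.

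Let $\theta$ vary in a coset $(f'',g'')+\cF'\times\cG'$, with $f''\perp\cF'$ and $g''\perp\cG'$. By the definition of $\cF'$, the variable $w$ in \eqref{packet} stays constant, both at $\bx$ and at $\bx\bx'$. The quantities $S$, $y$, $\xi$ and $\Omega$ are smooth in $\theta$ and independent of $h$, and $hx$ is bounded on the support of a wave packet. Consequently, the derivatives of $\phi$ along the coset satisfy
$$
|\de^\al\phi|\le C_\al\,h^{-|\al|}\,h^{m/2}\,\one_{\{|hx|\le C\}}\,\big(1+|z-\jet f''_h(x)|\big)^{-J-1}\ .
$$
Since $h^{-1}\le h^{-(k+2)/2}$, Lemma \ref{fresnel} applies on each coset, with $\Lambda=h^{-k-2}$ and $n=2(D-2J)$. Only bounded $f''$ and $g''$ contribute. Integrating over them, we get
$$
|I(x,z)|\lesssim h^{(k+2)(D-2J)+m/2}\,\one_{\{|hx|\le C\}}\int_{f''\perp\cF',\ |f''|\le C}\big(1+|z-\jet f''_h(x)|\big)^{-J-1}df''\ .
$$
We now integrate first in $z\in W$ and then in $x\in\bR^m$. The result is
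$$
|\Theta(\gamma)|\lesssim h^{(k+2)(D-2J)-m/2}\ ,
$$
uniformly in $\gamma$. The theorem follows from \eqref{duality} with $h=\tau/t$.
\end{proof}

\section{Groups with an abelian ideal of codimension one}

Suppose that $\fg$ has an abelian ideal $\fa$ of codimension one, and that $d\ge2$. Then $\fa\supset[\fg,\fg]$. Any sub-Laplacian can be written as $L=-X^2-\sum_bU_b^2$, where the $U_b$ form a basis of $\fa\cap\fg_1$. The map which sends $\omega\in\fa^*$ to the polynomial $\big(\omega(e^{x\operatorname{ad}X}U_b)\big)_b$ is injective, because $\fg_1$ generates $\fg$. Calling $V$ its image, we are in the situation of subsection \ref{semidirect} with
$$
H=\bR\ ,\qquad\dim V=d-1\ ,\qquad L_P=-\de_x^2+|P(x)|^2\ .
$$

\begin{proposition}\label{upper}
Let $F=F_R$ be supported in $[1/4,4]$ and satisfy $\|F\|_{H^j}\le C_jR^j$ for all integers $j\ge0$. Then $\|K_F\|_1\lesssim R^{d/2+\eps}$ for every $\eps>0$.
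\end{proposition}

Fix $\chi\in C_c^\infty(0,\infty)$ equal to 1 on $[1/16,4]$, and put $\phi_P(x)=\widehat{K_\chi}(P,x)$. This is a Schwartz function of $(P,x)$. Its spectral support with respect to $L_P$ lies in $\operatorname{supp}\chi$, and
$$
\widehat{K_F}(P,\cdot)=F(L_P)\phi_P\ .
$$

Fix $\eps\in(0,1)$ and let $\Lambda=R^\eps$. For $P(x)=\sum c_jx^j$ and $\rho\ge1$, set
$$
|P|_\rho=\Big(\sum_j|c_j|^2\rho^{2j}\Big)^{1/2}\ .
$$
Let $\rho_0$ be the least power of 2 with $\rho_0\ge R\Lambda$. Take $\zeta\in C_c^\infty(-2,2)$ equal to 1 on $[-1,1]$, and put $\zeta_\rho(P)=\zeta(|P|_\rho/\Lambda)$. For $\rho=1,2,4,\dots,\rho_0$ define
$$
\chi_\rho=\zeta_\rho-\zeta_{2\rho}\quad(\rho<\rho_0)\ ,\qquad\chi_{\rho_0}=\zeta_{\rho_0}\ .
$$
Then $\sum\chi_\rho=\zeta_1$. On the support of $\chi_\rho$ we have $|P|_\rho\le2\Lambda$, and also $|P|_\rho\gtrsim\Lambda$ if $\rho<\rho_0$.

\subsection{Confinement to an interval}
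Let $\one_\rho$ be the characteristic function of $[-2\rho,2\rho]$, and let $L_{P,\rho}=-\de_x^2+\one_\rho|P|^2$.

\begin{lemma}\label{confinement}
The norm $\|F(L_P)\phi_P-\one_\rho F(L_{P,\rho})\phi_P\|_2$ is negligible, uniformly in $\rho$ and in $P\in\operatorname{supp}\chi_\rho$.
\end{lemma}

\begin{proof}
First, the $L^2$ norm of $\phi_P$ on $\{|x|\ge\rho\}$ is negligible. This is clear if $\rho=\rho_0$. If $\rho<\rho_0$, it follows from the rapid decay of $\phi_P(x)$ in $(P,x)$, since $\Lambda\lesssim|P|_\rho\le|x|^s|P|_1$ on that set.

Let $\rho=\rho_0$. By finite propagation speed, for $|t|\le\rho$ the operators $\cos(t\sqrt{L_P})$ and $\one_\rho\cos(t\sqrt{L_{P,\rho}})$ agree on functions supported in $[-\rho,\rho]$. The Fourier transform of the even function $F(\la^2)$ has negligible $L^1$ norm on $\{|t|>\rho\}$. This proves the claim in this case.

Let $\rho<\rho_0$. By the equivalence of norms on polynomials of bounded degree, each of the intervals $\pm[\rho,2\rho]$ contains an interval $I_\pm$ of length $\gtrsim\rho$ on which $|P|\gtrsim\Lambda$. Let $\vartheta$ be a smooth function, equal to 1 between $I_-$ and $I_+$ and to 0 beyond them, with $|\vartheta|+|\vartheta'|+|\vartheta''|\lesssim1$.

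If $\psi$ has spectral support in $\operatorname{supp}\chi$, property (d) gives
$$
\big\||P|^j\psi\big\|_2+\big\||P|^j\psi'\big\|_2\le C_j\|\psi\|_2
$$
for all $j$, with $C_j$ independent of $P$. The commutator $[L_P,\vartheta]=-\vartheta''-2\vartheta'\de_x$ is supported on $I_+\cup I_-$, so $\|[L_P,\vartheta]\psi\|_2\lesssim\Lambda^{-j}\|\psi\|_2$.

We apply this to $\psi(t)=e^{itL_P}\phi_P$. Since $L_{P,\rho}\vartheta=L_P\vartheta$, the function $\vartheta\psi(t)$ solves the Schr\"odinger equations of both $L_P$ and $L_{P,\rho}$, up to a negligible error. Its initial value differs negligibly from $\phi_P$. By Duhamel's formula,
$$
\|e^{itL_P}\phi_P-\vartheta\psi(t)\|_2+\|e^{itL_{P,\rho}}\phi_P-\vartheta\psi(t)\|_2\le C_N(1+|t|)R^{-N}\ .
$$
As $\one_\rho\vartheta=\vartheta$, it remains to integrate against $\widehat F(t)$.
\end{proof}

\subsection{The $L^1$ estimate}

\begin{proof}[Proof of Proposition \ref{upper}]
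Define $K_\rho$ by
$$
\widehat{K_\rho}(P,\cdot)=\chi_\rho(P)\,\one_\rho\,F(L_{P,\rho})\phi_P\ .
$$
By Lemma \ref{confinement} and the rapid decay of $\phi_P$ in $P$, the difference $K_F-\sum_\rho K_\rho$ has negligible $L^2$ norm.

We first locate $K_\rho$. Differentiate in $P$ along directions of unit length for $|\cdot|_\rho$. On the support of $\chi_\rho$, the derivatives of $L_{P,\rho}$ of positive order are bounded operators of norm $O(\Lambda)$. By Duhamel's formula, the derivatives of order $j$ of $e^{itL_{P,\rho}}$ have norm $O\big(\Lambda^j(1+|t|)^j\big)$. Those of $F(L_{P,\rho})$ therefore have norm $O(\Lambda^jR^{j+1})$. The derivatives of $\chi_\rho$ and of $\phi_P\in L^2(\bR)$ are bounded.

Let $|\cdot|_\rho^*$ be the dual norm on $V^*$. By the Plancherel formula, $\|(|u|_\rho^*)^jK_\rho\|_2\lesssim\Lambda^dR\,(R\Lambda)^j$ for every $j$. Hence $K_\rho$ has negligible $L^2$ norm outside
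$$
B_\rho=\big\{(u,x):|u|^*_\rho\le R\Lambda^2,\ |x|\le2\rho\big\}\ .
$$
If $b_\rho$ denotes the volume of the unit ball of $|\cdot|_\rho$, then
\begin{equation}\label{volume}
|B_\rho|\lesssim\rho\,(R\Lambda^2)^{d-1}\,b_\rho^{-1}\ .
\end{equation}

To estimate $\|K_\rho\|_2$ we average over dilations, a device also used in \cite{HY}. Put $P^r(x)=rP(rx)$ for $1\le r\le2$. Let $\nu_P$ be the spectral measure of $\phi_P$ with respect to $L_P$; its mass is bounded uniformly in $P$. By homogeneity,
$$
\|\widehat{K_F}(P^r,\cdot)\|_2^2=r\,\|\widehat{K_{F(r^2\cdot)}}(P,\cdot)\|_2^2=r\int|F(r^2\la)|^2\,d\nu_P(\la)\ .
$$
The map $P\mapsto P^r$ has bounded Jacobian, and $|P|_\rho\le|P^r|_\rho$. Changing variables and averaging in $r$, we obtain
$$
\int_{|P|_\rho\le2\Lambda}\|\widehat{K_F}(P,\cdot)\|_2^2\,dP\lesssim\int_{|P|_\rho\le2\Lambda}\int\!\!\int_1^2|F(r^2\la)|^2\,dr\,d\nu_P(\la)\,dP\lesssim\Lambda^{d-1}b_\rho\,\|F\|_2^2\ .
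$$
By Lemma \ref{confinement}, $\|K_\rho\|_2^2\lesssim\Lambda^{d-1}b_\rho$. Together with \eqref{volume} and $\rho\lesssim R\Lambda$, this gives
$$
\|K_\rho\|_{L^1(B_\rho)}\lesssim R^{d/2}\Lambda^{3d/2}\ .
$$

There are $O(\log R)$ values of $\rho$. The errors which are negligible in $L^2$ are also negligible in $L^1$ on the ball $\{|\gamma|\le R^2\}$. Outside that ball, $K_F$ has negligible $L^1$ norm by Lemma \ref{tail}. Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{The range of the multiplier threshold}

\begin{proof}[Proof of Theorem \ref{quadratic}]
For the group of type (II) we have $J=k+1$ and $D=4J$. By \eqref{V}, its dimension is
$$
(1+J)+\big(1+D+D+(2D-1)+2\big)=17J+3\ .
$$
Theorem \ref{lower} gives
$$
\sigma(L)\ge2J(J+1)-\tfrac12\ge2J^2\ .
$$
Given $d\ge20$, take the largest $J$ with $17J+3\le d$, and multiply the group by $\bR^{d-17J-3}$. This does not decrease $\sigma$. By Lemma \ref{sigma}, the threshold of the product is at least $2(d-19)^2/289$, which exceeds $d^2/150$ for large $d$.
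\end{proof}

The groups of type (II) have a first layer of dimension five. Quadratic growth therefore occurs already for sums of five squares.

\begin{proof}[Proof of Theorem \ref{step}]
Take the group of type (I) with $k=s-2$ and $m>2(s-1)$. It has step $s$. Put $M'=\binom{m+k}k$, so that
$$
J=qM'\ ,\qquad D=qM\ ,\qquad M'/M=(s-1)/m\ .
$$
By \eqref{V},
$$
d=2q(M+M')+M(M+M')+(m+1)^2\ .
$$
By Theorem \ref{lower}, $\|\kappa_t\|_1\gtrsim t^{\sigma_0}$ for all large $t$, where $\sigma_0=sq(M-2M')-m/2$. Now
$$
\lim_{q\to\infty}\frac{\sigma_0}d=\frac s2\cdot\frac{m-2(s-1)}{m+s-1}\ ,
$$
and this tends to $s/2$ as $m\to\infty$. We conclude by Lemma \ref{sigma}. The opposite inequality for the supremum follows from \eqref{known}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{filiform}]
For $d=1$ the statement is contained in \eqref{known}. Let $d\ge2$, $\nu>d/2$, and let $F$ be supported in $[1/2,2]$ with $\|F\|_{H^\nu}\le1$. Multiply the Littlewood--Paley pieces of $F$ by a cutoff which is supported in $[1/4,4]$ and equals 1 on $[1/2,2]$. We get $F=\sum_RR^{-\nu}F_R$, where $R$ ranges over the powers of 2 and the $F_R$ satisfy the assumptions of Proposition \ref{upper} uniformly. Hence $\|K_F\|_1\lesssim1$. By (e), $\thr(L)\le d/2$, and equality follows from \eqref{known}.
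\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
Let $1\le X\le Y$. Let $G_2$ be a model filiform group, with dimensions $d_2$ and $Q_2$. If $s$ and $d_2$ are large enough, we can write
$$
(X,Y)=a_1(s,s)+a_2(1,Q_2/d_2)+a_3(1,1)\ ,
$$
with $a_j\ge0$ and $a_1+a_2+a_3=1$. Given $\eps>0$, the proof of Theorem \ref{step} provides a group $G_1$ of step $s$ on which $\|\kappa_t\|_1\gtrsim t^{(s-\eps)d_1/2}$ for all large $t$. Its dimensions satisfy $(s-\eps)d_1\le Q_1\le sd_1$.

Consider $G=G_1^{j_1}\times G'$, where $G'=G_2^{j_2}\times\bR^{j_3}$ has dimension $d'$. By Lemma \ref{sigma} and \eqref{known}, the exponent $\sigma$ of $G'$ is at least $(d'-1)/2$. By Theorem \ref{filiform}, Lemma \ref{sigma} and multiplicativity, it is at most $d'/2$. The exponent of $G_1$ is at most $sd_1/2$. Using multiplicativity and Lemma \ref{sigma} once more, we find that on $G$
$$
(s-\eps)j_1d_1+d'-1\le2\thr(L)\le sj_1d_1+d'+1\ .
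$$
Let $d\to\infty$ in such a way that $j_1d_1/d\to a_1$ and $j_2d_2/d\to a_2$. Then $2\thr(L)/d$ and $Q/d$ are eventually within $2\eps$ of $X$ and $Y$ respectively.
\end{proof}

We end by observing that the phenomenon is not confined to $p=1$.

\begin{corollary}
Let $s\ge2$ and $\eps>0$. There are a stratified group of step $s$ and a sub-Laplacian $L$ on it with the following property. If $1<p<\infty$, $\nu\ge0$ and
$$
\|F(L)\|_{L^p\to L^p}\le C\sup_{r>0}\|\chi_0\,F(r\,\cdot)\|_{C^\nu}
$$
for all bounded continuous $F$, then $\nu\ge Q\,|1/p-1/2|-\eps Q$.
\end{corollary}

\begin{proof}
By the proof of Theorem \ref{step}, we can arrange that $\sigma(L)\ge Q/2-\eps Q$. By duality we may assume that $p\le2$. Applying the hypothesis to $F(\la)=e^{-(1/2+it)\la}$ and using \eqref{Lp}, we obtain $\sigma(L)\le\nu+Q/p'$.
\end{proof}

\end{document}
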